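\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\F}{{\rm F}}
\newcommand{\E}{{\rm E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\OS}{{\rm OS}}
\newcommand{\gr}{{\rm gr}}
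\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{$\ell$-adic polylogarithms, toric arrangements and Bogomolov's conjecture on maximal pro-$2$ Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We prove Bogomolov's freeness conjecture for the maximal pro-$2$ Galois group $G$ of any field which contains an algebraically closed subfield and has no cyclic extension of odd prime degree:
\[
[G,G]\ \text{ is a free pro-$2$ group.}
\]
Neither the transcendence degree of the field nor the number of generators of $G$ is restricted.

For an arbitrary field containing an algebraically closed subfield, we show that the Sylow $2$-, $3$- and $5$-subgroups of the Galois group of any solvably closed extension have free commutator subgroups. For the separable closure this holds at every prime.

These statements are Galois counterparts of the freeness assertion in Goncharov's Freeness Conjecture. They follow from a freeness theorem for the group cut out by $\ell$-adic multiple polylogarithms, valid for all $\ell$. Its proof combines iterated integration on toric arrangements with a Kronecker substitution in characteristic $\ell$.
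\end{abstract}

\section{Introduction and the plan of the proof}

\subsection{The Freeness Conjecture and Galois groups}

\paragraph{1. The motivic Lie algebra of a field.}
Mixed Tate motives over a field $\F$ are expected to be the graded representations of a negatively graded Lie algebra ${\rm L}_\bullet(\F)$, whose degree $-1$ part is dual to $\F^\times\otimes\Q$. Goncharov's Freeness Conjecture \cite{Gon94} makes two predictions about the ideal ${\rm I}_\bullet(\F)$ of elements of degree $\leq -2$: it is a free Lie algebra, and its generators are dual to the classical polylogarithms. Goncharov and Rudenko \cite{GR18} established the predicted structure in weight four for a combinatorial model of ${\rm L}_\bullet(\F)$, and used it to prove Zagier's conjecture on $\zeta_\F(4)$. A companion statement, the Universality Conjecture, says that multiple polylogarithms detect every element of ${\rm L}_\bullet(\F)$. Kupers, Rudenko and Sierra proved it for number fields \cite{KRS26}.

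For a general field ${\rm L}_\bullet(\F)$ is not known to exist. Its $\ell$-adic counterpart does exist: it is a Galois group. The ideal ${\rm I}_\bullet(\F)$ corresponds to the subgroup which fixes all $\ell$-power roots of elements of $\F$. So the question of freeness can be asked unconditionally, and with finite coefficients.

\paragraph{2. Bogomolov's conjecture.}
Let $\ell$ be a prime. Denote by $\F(\ell)$ the maximal pro-$\ell$ Galois extension of $\F$, and put $G_\F(\ell)=\Gal(\F(\ell)/\F)$.

\begin{conjecture}[\cite{Bog95}, see also \cite{Pos05}, \cite{BT13}]\label{conj}
Let $\F$ be a field containing an algebraically closed subfield. Then the commutator subgroup of $G_\F(\ell)$ is a free pro-$\ell$ group.
\end{conjecture}

The special case in which $\F$ has no extensions of degree prime to $\ell$ concerns Sylow subgroups of absolute Galois groups. It is usually stated as a separate conjecture.

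For function fields of curves Conjecture \ref{conj} follows from Tsen's theorem. Positselski \cite{Pos05} extended the conjecture to all fields, proved the extended form for global fields, and related it to Koszul properties of Milnor $K$-theory. Quadrelli and Weigel \cite{QW22} proved it for groups of elementary type. By a recent theorem of Pstr\k{a}gowski \cite{Pst26}, this covers the case of finitely generated $G_\F(\ell)$. See \cite{Feu25} for further discussion. The groups arising from function fields are not finitely generated, and in dimension $\geq 2$ they are not covered by these results.

\paragraph{3. Main results.}
Here is our main result.

\begin{theorem}\label{main2}
Let $\F$ be a field which contains an algebraically closed subfield and has no cyclic extension of odd prime degree. Then the commutator subgroup of $G_\F(2)$ is a free pro-$2$ group.
\end{theorem}

In characteristic zero the hypothesis says that every element of $\F$ has roots of all odd orders. An example is the closure of $\C(x_1,\dots,x_n)$ under odd radicals. This field has Galois extensions with group $A_m$ for all $m\geq5$, so its absolute Galois group is far from being pro-$2$.

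Closed subgroups of a free pro-$2$ group are free, and all cup products of degree one classes vanish on them. So Theorem \ref{main2} has the following concrete consequence.

\begin{corollary}
Let $\F$ be as in Theorem \ref{main2}, of characteristic $\neq2$. Let $\E$ be obtained from the maximal abelian extension $\F^{\rm ab}$ by a tower of quadratic extensions. Then every conic over $\E$ has a rational point.
\end{corollary}

A field is {\it solvably closed} if it has no proper abelian extension. Our second result puts no condition on the extensions of the base field.

\begin{theorem}\label{mainS}
Let $\F$ be a field containing an algebraically closed subfield, and let $\Omega/\F$ be a Galois extension with $\Omega$ solvably closed. Let $P$ be a Sylow pro-$\ell$ subgroup of $\Gal(\Omega/\F)$.

a) If $\ell=2,3$ or $5$, then $[P,P]$ is a free pro-$\ell$ group.

b) The same is true for any $\ell$, provided that $\Omega$ has no separable extension of degree $d$ with $1<d<\ell$.
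\end{theorem}

Part a) applies to the maximal prosolvable quotient of the absolute Galois group. The case $\Omega=\F^{\rm sep}$ of part b) is the Sylow form of Conjecture \ref{conj}.

Both theorems are deduced in Section \ref{S7} from Theorems \ref{free} and \ref{univ} below. The norm residue isomorphism is not used.

\subsection{$\ell$-adic polylogarithms and toric arrangements}\label{S1.2}

\paragraph{Conventions.}
Cohomology has coefficients in $\FF=\Z/\ell\Z$. Subgroups of profinite groups are closed. Until the end of Section \ref{S7}, fields contain $\overline\Q\subset\C$, and varieties are defined over $\overline\Q$. We denote by $\mu$ the group of all roots of unity, and fix an isomorphism $\varepsilon\colon\Q_\ell/\Z_\ell\to\mu_{\ell^\infty}$. The Kummer class of a unit $u$ is written $[u]\in H^1$.

For a connected variety $X$, let $\pi(X)$ be the maximal pro-$\ell$ quotient of its \'etale fundamental group, that is, the pro-$\ell$ completion of $\pi_1(X(\C))$. A point of $X(\E)$ gives a homomorphism $G_\E(\ell)\to\pi(X)$, defined up to conjugation. We denote by $\Conf_n$ the variety of $n$ ordered distinct points of the affine line.

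\paragraph{1. The arrangement of all binomials.}
Let $V$ be a finite-dimensional $\Q$-vector space, and $\overline\Q[V]$ its group algebra, with basis $X^v$. We call $\zeta X^v$ a {\it monomial}, and $X^v-\zeta$ with $v\neq0$ a {\it binomial}. Here $\zeta\in\mu$. Put
\[
Y_V={\rm Spec}\ \overline\Q[V]\bigl[(X^v-\zeta)^{-1}\ :\ v\neq0,\ \zeta\in\mu\bigr].
\]
This scheme is a filtered inverse limit of varieties, which we call its {\it models}. A model is obtained from the torus $\Hom(M,{\mathbb G}_m)$, where $M\subset V$ is a $\Z$-lattice, by inverting finitely many binomials. A {\it monomial map} $Y_V\to\Conf_n$ is a morphism each of whose coordinates is zero or a monomial.

\paragraph{2. The polylogarithmic quotient.}
Suppose that $\F^\times$ is divisible by every prime $p\neq\ell$. Then $\F^{\rm ab}$ is generated by the $\ell$-power roots of elements of $\F$, and the commutator subgroup of $G_\F(\ell)$ is
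\[
N=\Gal(\F(\ell)/\F^{\rm ab})=G_{\F^{\rm ab}}(\ell).
\]
Choose a splitting $\F^\times=\mu\times\Lambda_\F$. The group $\Lambda_\F$, written additively, is a torsion-free $\Z_{(\ell)}$-module. The $\ell$-power roots of elements of $\F^\times$ form a divisible group. So the inclusion of $\Lambda_\F$ extends to a homomorphism
\[
V_\F:=\Lambda_\F\otimes\Q\lra(\F^{\rm ab})^\times,\qquad v\longmapsto\xi^v.
\]
For each finite-dimensional $V\subset V_\F$ it defines a point $\xi\in Y_V(\F^{\rm ab})$.

\begin{definition}
The group $N^{\rm pol}$ is the image of the homomorphism $N\to\varprojlim\pi(X)$ given by $\xi$. The limit is over all models $X$ of all $Y_V$, with base point $\xi$.
\end{definition}

Functions on $N^{\rm pol}$ are the $\ell$-adic versions, in the spirit of \cite{AI88}, \cite{Woj04}, of multiple polylogarithms whose arguments are radicals of elements of $\F$.

\begin{theorem}[Freeness]\label{free}
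Let $\ell$ be any prime, and $\F\supset\overline\Q$ a field whose multiplicative group is divisible by all primes $p\neq\ell$. Then $N^{\rm pol}$ is a free pro-$\ell$ group.
\end{theorem}

\begin{theorem}[Universality]\label{univ}
Let $\F\supset\overline\Q$. Suppose that over each finite extension of $\F$ inside $\F(\ell)$ every polynomial of degree $<\ell$ splits. Then the homomorphisms $G_\F(\ell)\to\pi(\Conf_n)$, for all $n$ and all points of $\Conf_n(\F)$, have trivial common kernel.
\end{theorem}

For $\ell=2$ the hypothesis of Theorem \ref{univ} is empty.

\paragraph{3. Why $N^{\rm pol}$ is free.}
We have to show that $H^2(N^{\rm pol})=0$. The simplest classes are the symbols $[1-\alpha]\cup[1-\beta]$, where $\alpha,\beta$ are $\ell$-power roots of elements of $\F$. Such a class is recorded by a function on the torsion points of a two-dimensional torus.

Suppose that this function is invariant under a large group of translations in a rational direction. Then the Steinberg relation rewrites the class as a sum of symbols with one entry in $\F^\times$, and these die on $N$. The rewriting extracts roots of order prime to $\ell$, which explains the hypothesis of Theorem \ref{free}.

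Modulo $\ell$, every function is a sum of functions of this kind. The reason is that a power series in $\FF[[t_0,t_1]]$ which vanishes on infinitely many curves $t_1=t_0^{\ell^b}$ is zero.

For a general class we proceed in three steps.
\begin{enumerate}
\item We filter the functions on $N^{\rm pol}$ by depth. Polylogarithms with arguments in $\F$ itself have depth smaller than their weight (Proposition \ref{drop}).
\item Integration along a cocharacter $\lambda$ is a homotopy operator. On $\lambda$-invariant elements it produces only polylogarithms with arguments in $\F$ (Proposition \ref{step}).
\item We decompose a cocycle into $\lambda$-invariant pieces for varying $\lambda$. The pieces are not cocycles, so we decompose their differentials in turn, and so on. A telescoping sum of iterated homotopies then trivializes the cocycle (Proposition \ref{key}).
\end{enumerate}

\subsection{Organization of the paper and related work}

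\paragraph{1. The structure of the paper.}
In Section \ref{S2} we recall unipotent functions on fundamental groups. In Section \ref{S3} we compute the cohomology of $Y_V$ and define the integration operators. Section \ref{S4} treats the depth filtration. Section \ref{S5} contains the main homological argument. Theorem \ref{free} is proved in Section \ref{S6}, and the remaining theorems in Section \ref{S7}.

\paragraph{2. Sources of the method.}
Charlton, Radchenko and Rudenko \cite{CRR25} described multiple polylogarithms on a torus, with rational coefficients, by means of Steinberg modules. The algebra in Lemma \ref{coh} is a mod $\ell$ relative of their construction. Extracting roots in order to realize a prescribed coproduct is an idea of Charlton, Gangl, Radchenko and Rudenko \cite{CGRR24}. Lowering the depth by moving a puncture to the origin is classical; a stronger reduction for motivic correlators is in \cite[Section 2]{GR18}. Fibrations of toric arrangements are studied in \cite{BD24}. The proof of Theorem \ref{univ} combines the degree argument of Bass and Tate \cite{BT73} with the covers of the line used by Anderson and Ihara \cite{AI88}. Reduction mod $2$ also yields freeness in the recent proof of the Deligne--Drinfeld conjecture by OpenAI, see \cite{Wil26}. That mechanism is different, and we do not use it.

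\paragraph{3. What is not proved here.}
We obtain the freeness of the commutator subgroup, but we do not identify its generators with classical polylogarithms. We make no claim about the motivic Lie algebra itself. Finally, we do not know how to avoid roots of order prime to $\ell$, so we do not settle Conjecture \ref{conj} for a field such as $\C(x,y)$.

\section{Unipotent functions on fundamental groups}\label{S2}

\paragraph{1. Symbols.}
Let $P$ be a finitely generated group, and $I\subset\FF[P]$ the augmentation ideal. Denote by $\cO_d(P)$ the space of functions $P\to\FF$ whose linear extension vanishes on $I^{d+1}$. The union of these spaces is the Hopf algebra of continuous functions on the pro-$\ell$ completion of $P$. The filtration respects the product and the coproduct. So we get a connected graded Hopf algebra
\[
\cH(P)=\bigoplus_{d\geq0}\cO_d(P)/\cO_{d-1}(P),\qquad\cH_1(P)=H^1(P).
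\]
The {\it symbol} of $g\in\cO_d(P)$ is the element of $H^1(P)^{\otimes d}$ given by
\[
(\sigma_1,\dots,\sigma_d)\longmapsto g\bigl((\sigma_1-1)\cdots(\sigma_d-1)\bigr).
\]
Symbols embed $\cH(P)$ into the tensor coalgebra of $H^1(P)$, equipped with the shuffle product. In particular, the map on $\cH$ induced by a group homomorphism is determined by the map on $H^1$.

For $g\in\cO_2(P)$ the symbol is the coboundary $g(\sigma\tau)-g(\sigma)-g(\tau)+g(1)$. Applying this to the $(2,d-2)$-component of the coproduct, we get:
\begin{equation}\label{integr}
\text{the cup product of the first two tensor factors of any symbol is zero.}
\end{equation}

For a connected variety $X$ we write $\cO_d(X)$ and $\cH(X)$ for the spaces attached to $\pi_1(X(\C))$.

\paragraph{2. Fibrations by punctured lines.}
Let $B$ be a smooth connected variety, and $s_1,\dots,s_m$ regular functions on $B$ with invertible differences. Put
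\begin{equation}\label{fib}
X=\{(y,z)\in B\times{\mathbb A}^1\ :\ z\neq s_i(y)\text{ for all }i\}.
\end{equation}
An example is $\Conf_{m+1}\to\Conf_m$. The fibration $X(\C)\to B(\C)$ has a continuous section with $z$ real and large. So $\pi_1(X)=\Phi\rtimes Q$, where $Q=\pi_1(B)$, and $\Phi$ is free on the loops around the punctures. The group $Q$ takes each of these loops to a conjugate loop. The next lemma is a form of a result of Falk and Randell \cite{FR85}.

\begin{lemma}\label{fiblemma}
a) Identify $\pi_1(X)$ with $\Phi\times Q$ by $\phi q\mapsto(\phi,q)$. Then
\[
\cO_d(X)=\sum_{i+j=d}\cO_i(\Phi)\otimes\cO_j(Q).
\]
b) Splitting off the first tensor factor of the symbol gives an exact sequence
\[
0\lra\cH(B)\lra\cH(X)\lra\bigl(H^1(X)/H^1(B)\bigr)\otimes\cH(X)\lra0.
\]
\end{lemma}

\begin{proof}
Put $F^n=\sum_{i+j=n}I_\Phi^iI_Q^j\subset I^n$. The group $Q$ acts trivially on the associated graded ring of $\FF[\Phi]$. So for $q\in Q$ and $u\in I_\Phi^i$ we have
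\[
(q-1)u=u(q-1)+(quq^{-1}-u)q\in F^{i+1}.
\]
It follows that $IF^n\subset F^{n+1}$, and hence $F^n=I^n$. This proves a).

It also shows that $A=\gr\,\FF[\pi_1X]$ is isomorphic to $\gr\,\FF[\Phi]\otimes\gr\,\FF[Q]$ as a left module over $\gr\,\FF[\Phi]$, which is the tensor algebra of $H_1(\Phi)$. So the multiplication $H_1(\Phi)\otimes A\to A$ is injective, with cokernel $\gr\,\FF[Q]$. Dualizing, we get b).
\end{proof}

\section{Integration on the arrangement of all binomials}\label{S3}

Fix a $\Q$-vector space $V$ of dimension $r$. Taking direct limits over the models $X$ of $Y_V$, we set
\[
\cN=\cN_V=\varinjlim H^*(X),\qquad\cO_d(Y_V)=\varinjlim\cO_d(X),\qquad\cH=\cH_V=\varinjlim\cH(X).
\]
Symbols embed $\cH$ into the tensor coalgebra of $\cN^1$. An element $\gamma\in\Hom(V,\Q_\ell)$ acts on $Y_V$ by the translation $X^v\mapsto\varepsilon(\gamma(v))X^v$, and so acts on $\cN$ and $\cH$.

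\subsection{The cohomology ring}

Let $\OS$ be the Orlik--Solomon algebra over $\FF$ of the set of all lines $L\subset V$, see \cite{OT92}. It has generators $\omega_L$, and $\OS=\bigoplus_{W\subset V}\OS_W$, where $\OS_W$ is spanned by the products $\omega_{L_1}\cdots\omega_{L_j}$ with $W=L_1\oplus\dots\oplus L_j$. Three distinct coplanar lines satisfy
\begin{equation}\label{os}
\omega_L\omega_{L'}=(\omega_L-\omega_{L'})\,\omega_{L''}.
\end{equation}

The group $\Hom(W,\mu)$ is identified with $\Hom(W,{\mathbb A}_f)$, where ${\mathbb A}_f$ is the ring of finite adeles. Let $S(W)$ be the space of locally constant $\FF$-valued functions on it with compact support. It is the union, over all $\Z$-lattices $M\subset W$, of the spaces of finitely supported functions on $\Hom(M,\mu)$. We have $S(W\oplus W')=S(W)\otimes S(W')$.

\begin{lemma}\label{coh}
There is an isomorphism of graded algebras
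\[
\cN=\bigoplus_{W\subset V}\OS_W\otimes S(W),
\]
where the summand of $W$ has degree $\dim W$. Kummer classes of monomials vanish. The class $[X^v-\zeta]$ is $\omega_{\Q v}$ times the characteristic function of $\{\chi:\chi(v)=\zeta\}$. The group $\Hom(V,\Q_\ell)$ acts by translations on $S(W)$, and trivially on $\OS$.
\end{lemma}

\begin{proof}
Let $\iota\colon X\hookrightarrow T$ be the inclusion of a model into its torus. A {\it layer} is a connected component of an intersection of removed hypersurfaces. It is a torsion translate of a subtorus, and the characters constant on it span a subspace $W\subset V$.

Near each point, $T-X$ is a hyperplane arrangement in logarithmic coordinates. By Brieskorn's lemma \cite{OT92}, the sheaf $R^j\iota_*\FF$ is the direct sum of constant sheaves on the layers of codimension $j$; compare \cite{Loo93}. The stalk for a given layer is the part of $\OS_W$ generated by the lines of the hypersurfaces containing this layer.

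Multiplication by $\ell$ on $T$ kills the positive degree cohomology of all layers. So in the limit the Leray spectral sequence gives $\cN^j=\varinjlim H^0(T,R^j\iota_*\FF)$. For $T=\Hom(M,{\mathbb G}_m)$, the possible layers with a given $W$ are indexed by $\Hom(M\cap W,\mu)$. This gives the formula. The isomorphism takes a class to its germs, so it is multiplicative, and the other claims follow.
\end{proof}

In particular $\cN^1=\bigoplus_LS(L)$. We call an element of $S(L)$ a {\it letter of direction $L$}. For $V'\subset V$ the maps $\cN_{V'}\to\cN_V$ and $\cH_{V'}\to\cH_V$ are injective.

\subsection{The homotopy attached to a cocharacter}

For $h\in\cH$, let $dh\in\cN^1\otimes\cH$ be obtained by splitting off the first letter of the symbol, with $d1=0$. This is a derivation of the shuffle product. By (\ref{integr}) it makes
\[
\cK=\cN\otimes\cH
\]
a graded commutative dg-algebra, with the grading of $\cN$ and with $d\,\cN=0$. One may think of $\cH$ as functions and of $\cN$ as closed forms. The differential commutes with translations.

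Let $\lambda\colon V\to\Q$ be a non-zero linear form, and $H=\ker\lambda$. A letter is {\it vertical} if its direction lies in $H$, and {\it horizontal} otherwise. Let $\cX_\lambda\subset\cN^1$ be the span of the horizontal letters. For $h\in\cH$ write
\[
dh=d'h+d''h,\qquad d'h\in\cX_\lambda\otimes\cH,\qquad d''h\in\cN_H^1\otimes\cH.
\]
Let $p_\lambda$ be the operator which replaces all horizontal letters by zero. It is defined on tensors in $\cN^1$, and also on $\cN$, where it is the projection onto the subalgebra $\cN_H$.

\begin{lemma}\label{limitfib}
a) Multiplication gives an isomorphism $\cN=\cN_H\oplus(\cX_\lambda\otimes\cN_H)$.

b) We have $p_\lambda\cH=\cH_H$, and $d'$ maps $\cH\cap\ker p_\lambda$ isomorphically onto $\cX_\lambda\otimes\cH$.
\end{lemma}

\begin{proof}
Any lattice lies in one of the form $M_H\oplus\Z v_0$ with $M_H\subset H$. Put $z=X^{v_0}$. A binomial with exponent $mv_0+u$, where $m>0$ and $u\in H$, is up to a monomial a product of factors $z-\zeta X^{-u/m}$. Hence there is a cofinal family of models of $Y_V$ of the form (\ref{fib}), in which $B$ is a model of $Y_H$, one of the $s_i$ is zero, and the others are monomials.

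Part a) is the limit of the Leray--Hirsch isomorphisms for these fibrations. The limit of Lemma \ref{fiblemma} b) says that $d'$ is surjective with kernel $\cH_H$.

Each of these fibrations has a continuous section with $z$ real, positive and small. It takes $[z]$ to zero, and the other classes $[z-s_i]$ to $[s_i]$, which vanish in $\cN_H$. So on symbols the pull-back by this section becomes $p_\lambda$. Thus $p_\lambda$ is a projector of $\cH$ onto $\cH_H$, and b) follows.
\end{proof}

So $p_\lambda$ is an endomorphism of the dg-algebra $\cK$. Denote by
\[
\textstyle\int_\lambda\colon\cX_\lambda\otimes\cH\lra\cH\cap\ker p_\lambda
\]
the inverse of $d'$. Define an operator $s_\lambda\colon\cK\to\cK$ of degree $-1$ by
\[
s_\lambda=0\ \text{ on }\cN_H\otimes\cH,\qquad s_\lambda(\eta\cdot x)=\bigl({\textstyle\int_\lambda}\eta\bigr)\cdot x\quad\text{for }\eta\in\cX_\lambda\otimes\cH,\ x\in\cN_H.
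\]

\begin{lemma}\label{homotopy}
One has $ds_\lambda+s_\lambda d=1-p_\lambda$. The complex $\cK$ is a resolution of $\FF$.
\end{lemma}

\begin{proof}
On $\cN_H\otimes\cH$ the left side equals $\int_\lambda d'=1-p_\lambda$. An element of the complementary summand has the form $w=dy-d''y$, where $y=s_\lambda w$ lies in $\cN_H\otimes\cH$ and $p_\lambda y=0$. Then $p_\lambda d''y=p_\lambda dy=0$. Applying the first case to $d''y$, we get
\[
s_\lambda dw=-s_\lambda d(d''y)=-d''y.
\]
Hence $ds_\lambda w+s_\lambda dw=w$, while $p_\lambda w=0$.

Thus $\cK$ is homotopy equivalent to the same complex for $H$. The second claim follows by induction on $\dim V$.
\end{proof}

\subsection{Directions and levels of the integrals}

Fix a $\Z_{(\ell)}$-lattice $\Lambda\subset V$. A linear form is {\it integral} if it maps $\Lambda$ to $\Z_{(\ell)}$. We say that a letter has {\it level $c$} if it is fixed by the group $\ell^{-c}\Hom(\Lambda,\Z_\ell)$. For example, $[X^v-\zeta]$ has level $c$ if $v\in\ell^c\Lambda$. A letter of level $c$ also has every smaller level.

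Let $\cA$ be a finite set of lines in $V$. We use the following notation.
\begin{itemize}
\item $\cN(\cA)=\bigoplus_W\OS(\cA)_W\otimes S(W)$ is the subalgebra generated by the letters with directions in $\cA$. Here $\OS(\cA)\subset\OS$ is generated by the $\omega_L$ with $L\in\cA$.
\item $\cH(\cA,c)\subset\cH$ is the Hopf subalgebra of elements whose symbols involve only letters of level $c$ with directions in $\cA$.
\item $\cK(\cA,c)=\cN(\cA)\otimes\cH(\cA,c)$. It is a subcomplex of $\cK$.
\item For integral $\lambda_1,\dots,\lambda_q$, the space $\cK(\cA,c;\lambda_1,\dots,\lambda_q)$ consists of the elements of $\cK(\cA,c)$ fixed by all translations $\ell^{-c}\lambda_i$. These translations act trivially on $\cH(\cA,c)$.
\end{itemize}

\begin{definition}
An integer $\kappa\geq0$ {\rm controls} the pair $(\cA,\lambda)$ if $\lambda$ is integral and $\lambda(\Lambda\cap L)\supset\ell^\kappa\Z_{(\ell)}$ for all $L\in\cA$. In this case $\lambda$ vanishes on no line of $\cA$, and we put
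\[
\cA*\lambda=\cA\cup\{(L+L')\cap\ker\lambda\ :\ L,L'\in\cA,\ L\neq L'\}.
\]
\end{definition}

\begin{proposition}\label{step}
Suppose that $\kappa$ controls $(\cA,\lambda)$.

a) Every element of $\cH(\cA,c)$ is the pull-back of an element of some $\cH(\Conf_n)$ by a monomial map with exponents in $\ell^{c-\kappa}\Lambda$.

b) For any integral $\lambda_2,\dots,\lambda_q$ we have
\[
s_\lambda\,\cK(\cA,c;\lambda,\lambda_2,\dots,\lambda_q)\subset\cK(\cA*\lambda,c-\kappa;\lambda_2,\dots,\lambda_q).
\]
\end{proposition}

\begin{proof}
1. Take a finite set of letters with directions in $\cA$, fixed by $\ell^{-c}\lambda$. Let $m$ be prime to $\ell$, and define $v_L\in L$ by $\lambda(v_L)=\ell^c/m$. Then $v_L\in\ell^{c-\kappa}\Lambda$. The $\ell$-component of the annihilator of $\Z v_L$ in $\Hom(L,\mu)$ is topologically generated by $\ell^{-c}\lambda$. So for $m$ sufficiently divisible, our letters are linear combinations of finitely many classes $[X^{v_L}-\zeta]$.

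Let $v_0$ be one of the $v_L$. Put $z=X^{v_0}$, and let $s_1,\dots,s_k$ be the corresponding monomials $\zeta X^{v_0-v_L}$. Their exponents lie in $\ker\lambda$, and the classes above are the $[z-s_i]$. Consider the monomial map
\[
\varphi=(0,s_1,\dots,s_k,z)\colon Y_V\lra\Conf_{k+2},
\]
and put $\cH'=\varphi^*\cH(\Conf_{k+2})$. The group $H^1(\Conf_{k+2})$ is spanned by the classes of differences of coordinates. Their pull-backs are zero, or classes of binomials with exponents $v_L$ or $v_L-v_{L'}$. Therefore
\[
\cH'\subset\cH(\cA*\lambda,c-\kappa).
\]

We claim that $\int_\lambda(a\otimes h)\in\cH'$ for each of our letters $a$ and each $h\in\cH'$. Lemma \ref{fiblemma} b), applied to $\Conf_{k+2}\to\Conf_{k+1}$, provides $g\in\cH'$ with $d'g=a\otimes h$. The continuous section which puts the last point just to the right of the first one shows that $p_\lambda\cH'\subset\cH'$, as in the proof of Lemma \ref{limitfib}. So $\int_\lambda(a\otimes h)=g-p_\lambda g$ lies in $\cH'$.

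2. Let $h\in\cH(\cA,c)$ have positive degree. All its letters are horizontal, so $h=\int_\lambda dh$. They are fixed by $\ell^{-c}\lambda$, since $\lambda$ is integral. Apply step 1 to any finite set containing them. By induction on the degree, $h\in\cH'$. This proves a). It also proves that for any letter $a$ with direction in $\cA$, fixed by $\ell^{-c}\lambda$,
\begin{equation}\label{intlevel}
{\textstyle\int_\lambda}\bigl(a\otimes\cH(\cA,c)\bigr)\subset\cH(\cA*\lambda,c-\kappa).
\end{equation}

3. To prove b), it suffices to treat an element $(x\otimes f)\otimes h$, where $x\in\OS(\cA)_W$ with $W\neq0$, $h\in\cH(\cA,c)$, and $f\in S(W)$ is fixed by $\ell^{-c}\lambda$ and all $\ell^{-c}\lambda_i$. Put $W'=W\cap\ker\lambda$. Repeated use of (\ref{os}) gives
\[
x=\sum_{L\in\cA,\ L\subset W}\omega_Lx_L,\qquad x_L\in\OS(\cA*\lambda)_{W'}.
\]
For each $L$ write $S(W)=S(L)\otimes S(W')$. The translation $\ell^{-c}\lambda$ acts only on the first factor. So $f\in S_0\otimes S(W')$, where $S_0\subset S(L)$ is its space of invariants.

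The restriction of $\ell^{\kappa-c}\lambda_i$ to $L$ is a $\Z_\ell$-multiple of that of $\ell^{-c}\lambda$, so it acts trivially on $S_0$. Hence $f$ is a sum of tensors $a\otimes f'$ with $a\in S_0$, and with $f'$ fixed by all $\ell^{\kappa-c}\lambda_i$. The operator $s_\lambda$ takes our element to the sum of the terms $\int_\lambda(a\otimes h)\cdot(x_L\otimes f')$. Now apply (\ref{intlevel}).
\end{proof}

\section{The depth filtration}\label{S4}

Let $\F$ be as in Theorem \ref{free}, and let $\cO$ be the Hopf algebra of continuous functions $N^{\rm pol}\to\FF$.

\begin{definition}
The space $D_d\subset\cO$ of functions of {\rm depth} $\leq d$ is the union of the images of $\cO_d(Y_V)$, over all finite-dimensional $V\subset V_\F$.
\end{definition}

This is an exhaustive filtration, compatible with the product and the coproduct. Put $\overline\cO=\gr^D\cO$ and $\cH_\infty=\bigcup_V\cH_V$. We get a surjection of connected graded Hopf algebras
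\[
\rho\colon\cH_\infty\lra\overline\cO.
\]
Every element of $\F^\times$ is uniquely of the form $\zeta\xi^v$ with $v\in\Lambda_\F$. So every point of $\Conf_n(\F)$ is the image of $\xi$ under a monomial map.

\begin{proposition}\label{drop}
Let $x\in\Conf_n(\F)$ and $d\geq1$. The homomorphism $N\to\pi(\Conf_n)$ given by $x$ pulls $\cO_d(\Conf_n)$ back into $D_{d-1}$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Write
\[
P=\pi_1(\Conf_n)=\Phi\rtimes Q,\qquad Q=\pi_1(\Conf_{n-1}).
\]
Let $u_1,\dots,u_{n-1}$ be the standard generators of $\Phi$. Given a word $w=(i_1,\dots,i_e)$, let $g_w(\phi q)$ be the coefficient of $(u_{i_1}-1)\cdots(u_{i_e}-1)$ in the Magnus expansion of $\phi$. By Lemma \ref{fiblemma} a) and the induction hypothesis, it is enough to show that $g_w$ pulls back into $D_{e-1}$ when $e\geq1$.

The group $P$ acts on the finite ring $R=\FF[\Phi]/I_\Phi^{e+1}$, viewed as a vector space, by $\phi q\cdot y=\phi\,(qyq^{-1})$. The action is unipotent, so it factors through an $\ell$-group. The value $g_w(\sigma)$ is the coefficient of $w$ in $\sigma\cdot1$.

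Put $i=i_1$, and let $J\subset R$ be the two-sided ideal generated by the $u_j-1$ with $j\neq i$. At most $e-1$ entries of $w$ differ from $i$. So the coefficient of $w$ vanishes on $J^e$.

Suppose that the braid $\phi q$ has zero linking numbers between the strand $i$ and all other strands. Then $\phi\in1+J$. Moreover, for $j\neq i$ we have $qu_jq^{-1}=f_ju_jf_j^{-1}$, where the total exponent of $u_i$ in $f_j$ is, up to sign, the linking number of the strands $i$ and $j$. So $f_j\in1+J$. Finally, $qu_iq^{-1}\equiv u_i$ modulo $J$, as $R/J$ is commutative. It follows that $\phi q$ acts trivially on $\gr_JR$.

Thus $P$ acts on $\gr_JR$ through these linking numbers modulo some $\ell^k$. Let $P'\subset P$ be the normal subgroup on which they vanish modulo $\ell^k$. A product of $e$ elements $\sigma-1$, with $\sigma\in P'$, maps $R$ into $J^e$. So the restriction of $g_w$ to $P'$ lies in $\cO_{e-1}(P')$. The same holds for the conjugates of $g_w$.

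Translating a configuration does not change the associated Galois homomorphism, up to conjugation, since $\Conf_n\cong{\mathbb A}^1\times\{x_i=0\}$. So we may assume that $x_i=0$. Then $x=\psi(\xi)$ for a monomial map $\psi$ whose $i$-th coordinate is zero. On a suitable model $X$ the other coordinates of $\psi$ are $\ell^k$-th powers of units, so $\pi_1(X)$ maps to $P'$. Hence $\psi^*g_w\in\cO_{e-1}(X)$.
\end{proof}

Combining Propositions \ref{step} a) and \ref{drop}, we get the following.

\begin{corollary}\label{dies}
Suppose that $\Lambda\subset\Lambda_\F$, and that $\kappa$ controls $(\cA,\lambda)$ for some $\lambda$. Then $\rho$ kills the positive degree part of $\cH(\cA,\kappa)$.
\end{corollary}

\section{Killing two-dimensional cohomology}\label{S5}

This section does not involve the field $\F$.

\subsection{The Kronecker substitution}

Let $\gamma_0,\gamma_1,\dots$ be commuting automorphisms of an $\FF$-vector space $S$. Fix $b_0\geq0$. For $q\geq1$ consider finitely supported families $(f_b)$ of elements of $S$, indexed by $b=(b_1,\dots,b_q)$ with $b_i\geq b_0$, such that
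\[
\gamma_if_b=\gamma_{i-1}^{\ell^{b_i}}f_b\qquad\text{for }i=1,\dots,q.
\]
Let $\Sigma_i$ denote summation over the index $b_i$. Let $\Theta'_q(S)$ be the space of such families killed by $\Sigma_1,\dots,\Sigma_{q-1}$. Let $\Theta_q(S)$ be the subspace killed by $\Sigma_q$ as well. Put $\Theta_0(S)=S$.

\begin{lemma}\label{kron}
Let $S_q$ be the space of continuous functions $\Z_\ell^{q+1}\to\FF$, and let $\gamma_0,\dots,\gamma_q$ be the translations by the basis vectors. Then for $q\geq1$ the map
\[
\Sigma_q\colon\Theta'_q(S_q)\lra\Theta_{q-1}(S_q)
\]
is surjective.
\end{lemma}

\begin{proof}
Put $t_i=\gamma_i-1$. Since $\FF$ has characteristic $\ell$, the invariance condition reads
\[
\bigl(t_i-t_{i-1}^{\ell^{b_i}}\bigr)f_b=0.
\]
Let $M_q$ be the dual of $\Theta_q(S_q)$. It is a compact $\FF[[t_0,\dots,t_q]]$-module, so $\bigcap_nt_q^nM_q=0$. Along with the lemma, we prove by induction that $t_q$ acts injectively on $M_q$. This holds for $M_0=\FF[[t_0]]$.

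Put $M=M_{q-1}$ and $t=t_{q-1}$. We have $\Theta_{q-1}(S_q)=\Theta_{q-1}(S_{q-1})\otimes S_0$, whose dual is $M[[t_q]]$. The space $\Theta'_q(S_q)$ is the direct sum, over $b\geq b_0$, of the kernels of $t_q-t^{\ell^b}$ on $\Theta_{q-1}(S_q)$. So the dual of $\Sigma_q$ is
\[
{\rm ev}\colon M[[t_q]]\lra\prod_{b\geq b_0}M,\qquad g\longmapsto\bigl(g(t^{\ell^b})\bigr)_b,
\]
and $M_q$ is its cokernel. Observe that
\begin{equation}\label{const}
\text{if }\ g(t^{\ell^b})\in t^{\ell^b}M\ \text{ for all $b$, then }\ g(0)\in\bigcap_bt^{\ell^b}M=0.
\end{equation}

Let ${\rm ev}(g)=0$. By (\ref{const}) we have $g=t_qg_1$. Since $t$ is injective on $M$, we get ${\rm ev}(g_1)=0$. Repeating this, we find that $g=0$. So $\Sigma_q$ is surjective.

Next, suppose that $t_q\cdot(m_b)=(t^{\ell^b}m_b)$ equals ${\rm ev}(g)$. Again $g=t_qg_1$, and then $(m_b)={\rm ev}(g_1)$. So $t_q$ is injective on $M_q$.
\end{proof}

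\subsection{Cocharacters in general position}

The number of cocharacters supplied by Lemma \ref{kron} depends on the function being decomposed. So we need a bound for the loss of level which is uniform over infinitely many cocharacters. Given a set of lines $\cA$ and linear forms $\lambda=(\lambda_1,\dots,\lambda_T)$, put
\[
\cA_0(\lambda)=\cA,\qquad\cA_t(\lambda)=\cA_{t-1}(\lambda)*\lambda_t.
\]

\begin{lemma}\label{generic}
Given a finite set of lines $\cA$ and $T\geq1$, there are integral linear forms $e_1,\dots,e_T$ and integers $b_0,\kappa\geq0$ with the following property. If all forms $\ell^{-b_0}(\lambda_t-e_t)$ are integral, then $\kappa$ controls $(\cA_{t-1}(\lambda),\lambda_t)$ for $t=1,\dots,T$.
\end{lemma}

\begin{proof}
Perform the construction at the generic point of the affine space of all tuples $\lambda$. The lines of $\cA_{t-1}(\lambda)$ do not depend on $\lambda_t$, so $\lambda_t$ vanishes on none of them. All lines which occur are spanned by vectors with polynomial coordinates.

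There is a non-empty Zariski open set on which these vectors are non-zero and pairwise non-proportional, and each $\lambda_t$ is non-zero on the vectors of $\cA_{t-1}(\lambda)$. On this set the construction commutes with specialization. Choose an integral point $(e_t)$ in it. The valuation of $\lambda_t$ on a generator of $\Lambda\cap L$, for each $L\in\cA_{t-1}(\lambda)$, is constant in an $\ell$-adic neighborhood of this point.
\end{proof}

Fix $\cA$, $T$ and the data of Lemma \ref{generic}. We call a tuple $\lambda$ satisfying its hypothesis {\it admissible}. For $0\leq t\leq T$ put
\[
C(t,c)=\sum_{\lambda\text{ admissible}}\cK(\cA_t(\lambda),c)\ \subset\ \cK.
\]
This is a subcomplex and an $\cN(\cA)$-submodule. It grows when $t$ increases or $c$ decreases.

\subsection{The telescoping homotopy}

Recall that $r=\dim V$. Here is the key statement.

\begin{proposition}\label{key}
If $t+r\leq T$, then every $2$-cocycle of $C(t,c)$ is a coboundary in $C(t+r,c-r\kappa)$.
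\end{proposition}

\begin{proof}
Write $C=C(t,c)$. We may assume that $r\geq2$, as otherwise $C^2=0$. Put
\[
\gamma_i=\ell^{-c}e_{t+1+i}\quad(0\leq i<r),\qquad\nu_i(b)=e_{t+1+i}-\ell^be_{t+i}\quad(1\leq i<r,\ b\geq b_0).
\]
Thus $\nu_i(b)$ is an admissible value of $\lambda_{t+1+i}$. The invariance condition in the definition of $\Theta'_q$ says that $f_b$ is fixed by the translations $\ell^{-c}\nu_i(b_i)$.

\vskip 2mm
1. {\it The structure of $C$.} By Lemma \ref{coh},
\begin{equation}\label{decomp}
C^j=\bigoplus_{\dim W=j}S(W)\otimes C_W,\qquad C_W=\sum_\lambda\OS(\cA_t(\lambda))_W\otimes\cH(\cA_t(\lambda),c).
\end{equation}
The translations $\gamma_i$ act trivially on $C_W$.

If $C_W\neq0$, then $W$ is spanned by lines of some $\cA_t(\lambda)$. We may take $\lambda_k=e_k$ for $k>t$. For $j>0$ the subspace $W\cap\ker e_{t+1}$ has dimension $j-1$, and is spanned by lines of $\cA_{t+1}(\lambda)$. Continuing, we see that $\gamma_0,\dots,\gamma_{j-1}$ are linearly independent on $W$.

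So they generate an open subgroup $\Z_\ell^j\subset\Hom(W,\Q_\ell)$, and $S(W)$ is a direct sum of copies of $S_{j-1}$. By Lemma \ref{kron}, the map
\begin{equation}\label{onto}
\Sigma_q\colon\Theta'_q(C^{q+1})\lra\Theta_{q-1}(C^{q+1})
\end{equation}
is surjective for $1\leq q<r$.

\vskip 2mm
2. {\it Decomposing a cocycle.} Let $w_0\in C^2$ be a cocycle. We construct families $z_q\in\Theta'_q(C^{q+1})$ and $w_q\in\Theta_q(C^{q+2})$, for $1\leq q<r$, such that
\[
\Sigma_qz_q=w_{q-1},\qquad w_q=dz_q.
\]
Given $w_{q-1}$, choose $z_q$ by (\ref{onto}). Since $d$ commutes with translations, $dz_q\in\Theta'_q(C^{q+2})$. Moreover $\Sigma_qdz_q=dw_{q-1}=0$. So $dz_q\in\Theta_q(C^{q+2})$, as required. As $C^{r+1}=0$, we have $w_{r-1}=0$.

\vskip 2mm
3. {\it Integrating the pieces.} For an index $b=(b_1,\dots,b_q)$ put $s_i=s_{\nu_i(b_i)}$. Note that $s_i$ depends on $b_i$ only. By (\ref{decomp}), the component $z_{q,b}$ is a sum of elements of degree $q+1$ of the spaces
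\[
\cK\bigl(\cA_t(\lambda),c;\nu_1(b_1),\dots,\nu_q(b_q)\bigr).
\]
The set $\cA_t(\lambda)$ depends only on $\lambda_1,\dots,\lambda_t$. So for each summand we may assume that $\lambda_{t+1+i}=\nu_i(b_i)$ for $1\leq i\leq q$. We enlarge $\cA_t(\lambda)$ to $\cA_{t+1}(\lambda)$ and apply Proposition \ref{step} b) repeatedly. For $0\leq i\leq q$, the operator $s_i\cdots s_1$ maps the summand to an element of degree $q+1-i>0$ of
\[
\cK\bigl(\cA_{t+1+i}(\lambda),\,c-i\kappa;\,\nu_{i+1}(b_{i+1}),\dots,\nu_q(b_q)\bigr).
\]
This has two consequences. First,
\[
y_q:=\sum_bs_q\cdots s_1z_{q,b}\ \in\ C(t+r,c-r\kappa).
\]
Second, $\nu_i(b_i)$ vanishes on no line of $\cA_{t+i}(\lambda)$. So the projector $p_{\nu_i(b_i)}$ kills $s_{i-1}\cdots s_1z_{q,b}$.

\vskip 2mm
4. {\it The telescope.} By the last remark and Lemma \ref{homotopy}, we have in $\cK$
\[
d\,s_q\cdots s_1z_{q,b}=\sum_{i=1}^q(-1)^{q-i}s_q\cdots\widehat{s_i}\cdots s_1z_{q,b}+(-1)^qs_q\cdots s_1w_{q,b}.
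\]
Sum this over $b$. The operator in the $i$-th term does not depend on $b_i$. So the terms with $i<q$ disappear, because $\Sigma_iz_q=0$. In the term with $i=q$ we use $\Sigma_qz_q=w_{q-1}$. Setting $\theta_0=w_0$ and $\theta_q=\sum_bs_q\cdots s_1w_{q,b}$, we get
\[
dy_q=\theta_{q-1}+(-1)^q\theta_q,\qquad1\leq q<r.
\]
Since $\theta_{r-1}=0$, the cocycle $w_0$ is the differential of a signed sum of $y_1,\dots,y_{r-1}$.
\end{proof}

\section{Proof of Theorem \ref{free}}\label{S6}

\paragraph{1. Passing to the associated graded.}
A pro-$\ell$ group is free if and only if its $H^2$ with coefficients in $\FF$ vanishes \cite[I.4.2]{Ser97}. The continuous cochain complex of $N^{\rm pol}$ is the cobar complex of $\cO$. The depth filtration on it is exhaustive and bounded below, and its associated graded is the cobar complex of $\overline\cO$. So it suffices to prove that
\begin{equation}\label{goal}
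{\rm Ext}^2_{\overline\cO}(\FF,\FF)=0
\end{equation}
in the category of $\overline\cO$-comodules.

\paragraph{2. An injective resolution.}
Consider the coinvariants of $\rho$:
\[
\cM=\{h\in\cH_\infty\ :\ (1\otimes\rho)\Delta h=h\otimes1\}.
\]
This is a graded subalgebra, and $\Delta\cM\subset\cH_\infty\otimes\cM$. It contains every graded subcoalgebra whose positive degree part is killed by $\rho$.

By a theorem of Milnor and Moore \cite[Theorem 4.7]{MM65}, a connected graded Hopf algebra over a field is a cofree comodule over any graded Hopf quotient. Hence $\cH_\infty\cong\cM\otimes\overline\cO$ is an injective right $\overline\cO$-comodule.

Put $\cN_\infty=\bigcup_V\cN_V$. By Lemma \ref{homotopy}, the complex $\cN_\infty\otimes\cH_\infty$ is a resolution of $\FF$. Its differential removes letters on the left, so it commutes with the right coaction. Therefore
\[
{\rm Ext}^2_{\overline\cO}(\FF,\FF)=H^2(\cN_\infty\otimes\cM).
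\]

\paragraph{3. Trivializing a cocycle.}
Let $z\in\cN_\infty^2\otimes\cM$ be a cocycle. We can choose a finite-dimensional $V\subset V_\F$, a finite set $\cA$ of lines in $V$, and a finite-dimensional graded left subcomodule $\cM'\subset\cM\cap\cH_V$, so that
\[
z\in\cN(\cA)\otimes\cM',\qquad d\cM'\subset\cN(\cA)\otimes\cM'.
\]
Let $r=\dim V$, and let $n$ be the top degree of $\cM'$. Let $\Lambda\subset\Lambda_\F$ be a $\Z_{(\ell)}$-lattice in $V$. It exists because $\Lambda_\F$ is a $\Z_{(\ell)}$-module. Apply Lemma \ref{generic} with $T=(n+1)r+1$, and put
\[
C_k=C\bigl(kr,(T-kr)\kappa\bigr),\qquad0\leq k\leq n+1.
\]
By Proposition \ref{key}, each inclusion $C_k\subset C_{k+1}$ induces zero on $H^2$.

Consider the complexes
\[
C_k\otimes\cM'=C_k\otimes_{\cN(\cA)}\bigl(\cN(\cA)\otimes\cM'\bigr).
\]
Their differential is the sum of $d\otimes1$ and an operator which lowers the degree in $\cM'$ by one. We view $z$ as a cocycle of $C_0\otimes\cM'$, using the inclusion $\cN(\cA)\otimes1\subset C_0$.

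Suppose that $z$ is cohomologous in $C_k\otimes\cM'$ to a cocycle of $\cM'$-degree $\leq n-k$. The component of degree $n-k$ of that cocycle is killed by $d\otimes1$. So it equals $(d\otimes1)y$ for some $y\in C_{k+1}\otimes\cM'_{n-k}$. Subtracting the full differential of $y$, we get a cocycle of $\cM'$-degree $\leq n-k-1$. After $n+1$ steps we find that $z$ is a coboundary in $C_{n+1}\otimes\cM'$.

Now $C_{n+1}=C(T-1,\kappa)$, and $\kappa$ controls $(\cA_{T-1}(\lambda),\lambda_T)$ for every admissible $\lambda$. By Corollary \ref{dies}, all Hopf algebras $\cH(\cA_{T-1}(\lambda),\kappa)$ lie in $\cM$. So multiplication defines a map of complexes
\[
C_{n+1}\otimes\cM'\lra\cN_\infty\otimes\cM,
\]
which takes $z$ to $z$. Hence $z$ is a coboundary. This gives (\ref{goal}), and Theorem \ref{free} is proved. \qed

\section{Universality and the end of the proofs}\label{S7}

\paragraph{1. Proof of Theorem \ref{univ}.}
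Let $\E$ be a finite extension of $\F$ inside $\F(\ell)$, so that $G_\E(\ell)=\Gal(\F(\ell)/\E)$. Denote by $Z(\E)\subset G_\E(\ell)$ the common kernel of the homomorphisms given by all points of all $\Conf_n(\E)$. Every such $\E$ is reached from $\F$ by a tower of cyclic extensions of degree $\ell$, and the groups $G_\E(\ell)$ have trivial intersection. So it suffices to prove that
\[
Z(\E)\subset Z(\E')\qquad\text{for }\E'=\E(\alpha),\quad\alpha^\ell\in\E,\quad\alpha\notin\E.
\]

Let $\sigma\in Z(\E)$. The point $(0,\alpha^\ell)\in\Conf_2(\E)$ shows that $\sigma$ fixes $\alpha$. Take $y\in\Conf_n(\E')$. Write $y_i=f_i(\alpha)$, where $f_i\in\E[z]$ has degree $<\ell$. By hypothesis, all roots of the polynomials $f_i-f_j$ lie in $\E$. Choose a finite $\mu_\ell$-stable set $\Sigma\subset\E$ containing these roots and $0$. Put
\[
U={\mathbb A}^1_\E-\Sigma,\qquad U'={\mathbb A}^1_\E-\{s^\ell:s\in\Sigma\}.
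\]
We have a morphism $f=(f_i)\colon U\to\Conf_n$, and a cyclic \'etale cover $U\to U'$, $z\mapsto z^\ell$.

Let $\Pi$ and $\Pi'$ be the maximal pro-$\ell$ quotients of the arithmetic fundamental groups of $U$ and $U'$. Since the cover is Galois of degree $\ell$, the map $\Pi\to\Pi'$ is injective. The curve $U'$ is a fiber of $\Conf_{m+1}\to\Conf_m$, where $m$ is the number of its finite punctures. By Lemma \ref{fiblemma} a), its geometric pro-$\ell$ fundamental group injects into $\pi(\Conf_{m+1})$. That group maps onto the kernel of $\Pi'\to G_\E(\ell)$. Hence the composition
\begin{equation}\label{inj}
\Pi\lra\Pi'\lra\pi(\Conf_{m+1})\times G_\E(\ell)
\end{equation}
is injective.

Choose a point $\beta\in U(\E)$. The points $\alpha$ and $\beta$ provide lifts $\sigma_\alpha,\sigma_\beta\in\Pi$ of $\sigma$. Their images $\alpha^\ell$ and $\beta^\ell$ in $U'$ are both $\E$-rational. Since $\sigma\in Z(\E)$, the map (\ref{inj}) takes both lifts to $(1,\sigma)$. So $\sigma_\alpha=\sigma_\beta$.

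Now apply $f$. The image of $\sigma_\beta$ in $\pi(\Conf_n)$ is trivial, because $f(\beta)$ is $\E$-rational. So $\sigma$ lies in the kernel of the homomorphism given by $f(\alpha)=y$. Theorem \ref{univ} is proved. \qed

\paragraph{2. Combining freeness and universality.}
From now on the characteristic is arbitrary.

\begin{theorem}\label{general}
Let $\F$ be a field containing an algebraically closed subfield. Suppose that:

i) $\F$ has no cyclic extension of prime degree $\neq\ell$;

ii) no finite extension of $\F$ inside $\F(\ell)$ has a separable extension of degree $d$ with $1<d<\ell$.

\noindent Then the commutator subgroup of $G_\F(\ell)$ is a free pro-$\ell$ group.
\end{theorem}

\begin{proof}
First let $\F$ have characteristic zero. By Kummer theory and i), the group $\F^\times$ is divisible by all primes $\neq\ell$. So $N^{\rm pol}$ is defined, and it is free by Theorem \ref{free}. Each point of $\Conf_n(\F)$ is the image of $\xi$ under a monomial map. So the kernel of $N\to N^{\rm pol}$ is contained in the common kernel considered in Theorem \ref{univ}, which is trivial by ii).

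Let $\F$ have characteristic $p>0$. Conditions i), ii) and the conclusion depend only on the absolute Galois group $\Gal_\F$. So it is enough to realize this group by a field containing $\overline\Q$. We may assume that $\F$ is perfect.

Let ${\rm K}$ be the compositum of $\overline\Q_p$ and the fraction field of the Witt ring $W(\F)$. Since $\F\supset\overline\FF_p$, the field ${\rm K}$ is henselian with residue field $\F$ and value group $\Q$. So $\Gal_{\rm K}$ is an extension of $\Gal_\F$ by a pro-$p$ group. The $p$-cohomological dimension of $\Gal_\F$ is at most one, so the extension splits \cite[I.3.4, II.2.2]{Ser97}. The fixed field of a section contains $\overline\Q$, and its absolute Galois group is isomorphic to $\Gal_\F$.
\end{proof}

\paragraph{3. Proof of Theorem \ref{main2}.}
This is the case $\ell=2$ of Theorem \ref{general}, where condition ii) is empty. \qed

\paragraph{4. Proof of Theorem \ref{mainS}.}
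A solvably closed field has no separable extension of degree $2$, $3$ or $4$. So a) follows from b).

To prove b), let $\F'$ be the fixed field of $P$ in $\Omega$. Since $\Omega$ has no cyclic extension of degree $\ell$, we have $\Omega=\F'(\ell)$ and $P=G_{\F'}(\ell)$. Any cyclic extension of $\F'$ lies in $\Omega$, so its degree is a power of $\ell$. Any separable extension of degree $<\ell$ of a field between $\F'$ and $\Omega$ also lies in $\Omega$, so it is trivial. Thus $\F'$ satisfies conditions i) and ii) of Theorem \ref{general}. \qed

\end{document}
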